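# Optimal space bounds for random CNFs in Polynomial Calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the space needed to refute random $k$-CNFs in *Polynomial Calculus with Resolution* (PCR). Over any field, with high probability, every PCR refutation of a random 3-CNF with $n$ variables and $O(n)$ clauses stores at some point $\Omega(n)$ distinct monomials, *each of degree* $\Omega(n)$. The total space of such formulas in PCR is therefore $\Theta(n^2)$.

More generally, for a random $k$-CNF with $\Delta n$ clauses, let $S=n/(\Delta^{1/(k-2)}\log\Delta)$. From the unsatisfiability threshold up to $\Delta=(n/\log^2 n)^{k-2}$, monomial space is $\Theta(S)$ and total space is $\Theta(S^2)$. The corresponding bounds hold in Resolution.

We also construct 3-CNFs of Resolution width at least $s^2$ and monomial space $O(s)$ in characteristic 2. Thus the general square-root bound of Galesi, Kołodziejczyk and Thapen cannot be improved.

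## 1 Introduction

The space of a refutation is the memory needed to check it line by line. For Resolution and PCR there are two usual ways to measure it [ABRW02]. One counts the clauses or monomials in memory. The other, *total space*, counts all occurrences of variables. Any unsatisfiable CNF in $n$ variables can be refuted with $O(n)$ clauses or monomials and total space $O(n^2)$.

Bennett, Bonacina, Galesi, Huynh, Molloy and Wollan [BBG+15] proved that random 3-CNFs of constant density need $\Omega(n)$ monomials in PCR and total space $\Omega(n^2)$ in Resolution. This extended the results of [BG15, BGT14] for $k\ge4$. Roberts [Rob16] later found the optimal constant in their matching lemma.

Two general theorems now relate space to Resolution width. If a $k$-CNF needs width $w$, then it needs total space $\Omega((w-k)^2)$ in Resolution [Bon16] and monomial space $\Omega(\sqrt{w-k})$ in PCR [GKT25].

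These results leave total space in PCR open. Quadratic bounds are known for formulas with wide clauses [ABRW02], but to our knowledge no bound superlinear in $n$ was known for CNFs of bounded width.

The exact dependence on the density $\Delta$ was also unknown. For $k=3$, clause space in Resolution is $\Omega(n/\Delta^{1+\epsilon})$ [BSG03], while the refutations of [BKPS02] give $O(n/\Delta)$.

**Results.** Let $\mathcal R(n,\Delta,k)$ be the distribution of $\Delta n$ independent uniform clauses, each on $k$ distinct variables out of $n$. We write $\log$ for $\log_2$.

**Theorem 1.1.** *Fix $k\ge3$. Let $2\le\Delta\le(n/\log n)^{k-2}$, let $\varphi\sim\mathcal R(n,\Delta,k)$, and put*
$$S=\frac{n}{\Delta^{1/(k-2)}\log\Delta}.$$
*With high probability the following hold over every field, with constants depending only on $k$.*

1. *Every PCR refutation of $\varphi$ has a configuration with $\Omega(S)$ distinct monomials of degree $\Omega(S)$. Every Resolution refutation has one with $\Omega(S)$ clauses of width $\Omega(S)$. Both systems thus need total space $\Omega(S^2)$.*
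2. *Every semantical PCR refutation of $\varphi$ has monomial space $\Omega(S)$.*
3. *If $\varphi$ is unsatisfiable, then in both systems it has a refutation that stores $O(S)$ clauses or monomials and has total space $O(S^2+S\log\Delta)$.*

For $k=3$ and constant $\Delta$, this contains the main theorem of [BBG+15] and adds the optimal $\Omega(n^2)$ bound for PCR.

Monomial space and clause space are $\Theta(S)$ throughout the stated range. Above it they are constant, by monotonicity. Total space is $\Theta(S^2)$ for $\Delta\le(n/\log^2n)^{k-2}$. For larger $\Delta$ it is $O(\log^2 n)$, and we do not determine its order. Since minimal width is at most clause space plus $k$ [AD08], Resolution width and PCR degree are also $\Theta(S)$.

The lower bounds use only the following property, which is much weaker than the expansion by a factor close to 2 used in [BBG+15].

**Definition 1.2.** Let $0<\eta<1$. A CNF is **$(N,\eta)$-sparse** if every set $B$ of at most $N$ variables contains all the variables of at most $(1-\eta)|B|$ clauses.

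**Theorem 1.3.** *Let $\varphi$ be an $(N,\eta)$-sparse $k$-CNF, and let $s$ be an integer with $2\le k\le s\le\eta N/24$. Over any field, every PCR refutation of $\varphi$ has a configuration with more than $s$ distinct monomials that each involve more than $s$ variables. Every semantical PCR refutation has monomial space greater than $s$.*

One might hope to replace sparsity by a width lower bound, that is, to remove the square root from [GKT25]. This is impossible in general.

**Theorem 1.4.** *For every $s\ge1$ there is a 3-CNF that needs Resolution width at least $s^2$ and has a PCR refutation of monomial space $O(s)$ over every field of characteristic 2.*

We do not know whether such a separation holds in characteristic 0.

**Outline of the paper.** Section 2 fixes notation. Section 3 associates a matroid with a sparse formula and proves a version of Hall's Lemma for it. The rank function is a standard construction, familiar from Hrushovski's predimension [Hru93].

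Section 4 studies the polynomials implied by low-rank parts of the formula. It uses the reduction operator of Alekhnovich and Razborov [AR03] (see also [MN15]). Section 5 extends the locality lemma of [ABRW02, BG15] from products of assignments to matroids.

Section 6 proves Theorem 1.3. The difficulty is that a configuration may hold far too many low-degree monomials for a locality argument. We split each polynomial at a threshold depending on the polynomial, and show that the low part can be discarded. The plan of stopping at the first bad line and replaying the refutation under a restriction comes from [BGT14].

Section 7 proves Theorem 1.1. The upper bound ends with the reduction to 2-SAT from [BKPS02]. It gains the factor $\log\Delta$ by adapting the way Feige, Krivelevich and Reichman [FKR16] find small contagious sets in random graphs. The probabilistic estimates are in Appendices A and B, and Theorem 1.4 is proved in Appendix C.

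## 2 Preliminaries

Let $X$ be the set of variables and $\mathbb F$ a field. **PCR** works with polynomials in $\mathbb F[X,\overline X]$, where $\bar x$ is a formal variable standing for $\neg x$. A clause $C$ is encoded by the monomial $tr(C)$, which has a factor $\bar x$ for each literal $x$ and a factor $x$ for each literal $\neg x$.

The **axioms** are the $tr(C)$ for $C\in\varphi$, together with $x^2-x$ and $x+\bar x-1$ for $x\in X$. From $p$ and $q$ one may infer $ap+bq$ for $a,b\in\mathbb F$. From $p$ one may infer $vp$ for $v\in X\cup\overline X$.

A **refutation** is a sequence of sets of polynomials $\mathfrak M_0=\emptyset,\dots,\mathfrak M_\ell\ni1$, called **configurations**. Each step downloads an axiom, adds a polynomial inferred from the current configuration, or erases polynomials. A **semantical** refutation may also pass to any subset of the ideal generated by the current configuration.

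**Monomial space** is the largest number of distinct monomials in a configuration. **Total space** is the largest number of occurrences of variables. Resolution refutations, with their clause space and total space, are defined in the same way.

A semantical refutation can download all the axioms and infer 1 at once. So the total space bound in Theorem 1.1 cannot extend to semantical refutations.

**Fact 2.1** ([ABRW02]). *PCR simulates a Resolution refutation by storing $tr(C)$ in place of each clause $C$, along with $O(1)$ further terms whose degree exceeds the width by at most one.*

Indeed, suppose $m$ encodes a resolvent on $x$. Multiplying one variable at a time gives $m\bar x$, $mx$ and $m(x+\bar x-1)$, and $m$ is a linear combination of these.

We also read a polynomial as a function on $\{0,1\}^X$, with $\bar x=1-x$. Its *monomials* are always those of the formal polynomial. We write $\mathrm{var}(m)\subseteq X$ for the set of variables underlying a monomial or clause $m$, and extend this to sets by taking unions.

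A partial assignment $\alpha$ **kills** $m$ if it makes a factor of $m$ zero. We write $p|_\alpha$ for the restriction of the function $p$, and $\chi_\alpha$ for the indicator function of the extensions of $\alpha$.

In a matroid with rank function $r$, the **closure** of $A$ is $\mathrm{cl}(A)=\{x:r(A\cup\{x\})=r(A)\}$. A set $W$ is **independent over $A$** if $r(A\cup W)=r(A)+|W|$. We use Rado's theorem, applied to the contraction by $A$.

**Theorem 2.2** ([Rad42]). *Suppose $r(A\cup\bigcup_{i\in J}U_i)\ge r(A)+|J|$ for every $J\subseteq\{1,\dots,h\}$. Then there are distinct $u_i\in U_i$ such that $\{u_1,\dots,u_h\}$ is independent over $A$.*

## 3 A Hall's Lemma for sparse formulas

Until the end of Section 6, fix $\varphi$ and $s$ as in Theorem 1.3, and put $R=12s\le\eta N/2$.

For $B\subseteq X$, let $\varphi[B]$ consist of the clauses with all their variables in $B$. Let $\mathrm{Sol}(B)$ be the set of assignments to $B$ that satisfy $\varphi[B]$. Define
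$$\delta(B)=|B|-|\varphi[B]|,\qquad r(A)=\min\big(\{R\}\cup\{\delta(B):A\subseteq B,\ |B|\le N\}\big).$$
Sparsity says that $\delta(B)\ge\eta|B|$ whenever $|B|\le N$. Call $A$ **closed** if $\mathrm{cl}(A)=A$ and $r(A)<R$.

**Lemma 3.1.** *The function $r$ is the rank function of a matroid on $X$. The empty set is closed, and every closed $A$ satisfies $|A|\le N$ and $\delta(A)=r(A)$.*

*Proof.* The function $r$ is integer-valued and monotone, and it vanishes exactly on $\emptyset$. If $r(A)<R$, call a set $B$ attaining the minimum a *witness* for $A$. A witness has size at most $(R-1)/\eta\le N/2-1$. Adding $x$ to a witness shows that $r(A\cup\{x\})\le r(A)+1$, and this inequality is trivial if $r(A)=R$.

The number of clauses inside a set is supermodular, so $\delta$ is submodular. If $A,A'$ have witnesses $B,B'$, then $|B\cup B'|\le N$ and
$$r(A\cup A')+r(A\cap A')\le\delta(B\cup B')+\delta(B\cap B')\le r(A)+r(A').$$
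If $A$ or $A'$ has rank $R$, submodularity follows from monotonicity. So $r$ is a matroid rank function.

Finally, a witness $B$ for a closed set $A$ has $r(B)\le\delta(B)=r(A)$, and hence $B=A$. ∎

**Lemma 3.2.** *Let $A\subseteq B$ be closed, and let $W\subseteq B$ be independent over $A$. Then some assignment $\gamma$ to $B\setminus(A\cup W)$ satisfies every clause of $\varphi[B]\setminus\varphi[A]$. In particular, any member of $\mathrm{Sol}(A)$ and any assignment to $W$ have a common extension in $\mathrm{Sol}(B)$.*

*Proof.* Let $J\subseteq\varphi[B]\setminus\varphi[A]$ and $V=\mathrm{var}(J)\setminus(A\cup W)$. Then
$$r(A)+|W|=r(A\cup W)\le\delta(A\cup W\cup V)\le\delta(A)+|W|+|V|-|J|.$$
Since $\delta(A)=r(A)$, we get $|V|\ge|J|$. By Hall's theorem, the clauses can be matched to distinct variables of $B\setminus(A\cup W)$ occurring in them. Set each matched variable so that it satisfies its clause. ∎

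## 4 Local consequences

Let $\mathrm{Fun}(A)$ be the space of functions $\{0,1\}^X\to\mathbb F$ that depend only on $A$. It has the basis $x_U=\prod_{x\in U}x$, for $U\subseteq A$. For closed $A$, let $I(A)$ be the subspace of functions vanishing on $\mathrm{Sol}(A)$. If $A\subseteq B$ are closed, then $I(A)\subseteq I(B)$.

For $t<R$, put
$$P_t=\sum_{A}\mathrm{Fun}(A),\qquad Z_t=\sum_{A}I(A),$$
where both sums range over closed $A$ with $r(A)\le t$. Write $Z=Z_{R-1}$. The product of $f\in\mathrm{Fun}(U)$ with a member of $I(A)$ lies in $I(\mathrm{cl}(A\cup U))$, provided this closure has rank below $R$. Hence
$$fZ_t\subseteq Z_{t+r(U)}\qquad\text{if }f\in\mathrm{Fun}(U)\text{ and }t+r(U)<R.\tag{1}$$

Fix an order on $X$, and write $U\prec V$ if the largest element of the symmetric difference lies in $V$. This linear order extends inclusion. It is preserved when a set disjoint from $U\cup V$ is added to both sides. For $f\ne0$, let $\mathrm{lead}(f)$ be the largest $U$ such that $x_U$ occurs in the expansion of $f$.

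A restriction sends each $x_V$ to $0$ or to some $x_{V'}$ with $V'\subseteq V$. Therefore *assigning variables outside $\mathrm{lead}(f)$ does not change $\mathrm{lead}(f)$.*

A set $U$ of rank below $R$ is **irreducible** if it is not the lead of any member of $I(\mathrm{cl}(U))$.

**Lemma 4.1.** *Let $U$ be irreducible and $A=\mathrm{cl}(U)$. Let $W$ be independent over $A$, and let $B\supseteq A\cup W$ be closed. Then $U\cup W$ is not the lead of any member of $I(B)$.*

*Proof.* Suppose $f\in I(B)$ has lead $U\cup W$, and take $\gamma$ from Lemma 3.2. Then $f|_\gamma$ has the same lead and vanishes on $\mathrm{Sol}(A)\times\{0,1\}^W$.

Write $f|_\gamma=\sum_{V\subseteq W}x_Vf_V$ with $f_V\in\mathrm{Fun}(A)$. Every $f_V$ vanishes on $\mathrm{Sol}(A)$. So $f_W$ lies in $I(A)$ and has lead $U$, a contradiction. ∎

The next lemma is the argument of [AR03] in our setting.

**Lemma 4.2.** *Let $t<R$.*

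- (a) *Every $f\in P_t$ is congruent modulo $Z_t$ to a linear combination of $x_U$ with $U$ irreducible and $r(U)\le t$.*
- (b) *If $0\ne f\in P_t$ has an irreducible lead, then $f\notin Z$.*
- (c) *For closed $B$, we have $Z\cap\mathrm{Fun}(B)=I(B)$.*

*Proof.* Let $B$ be closed. By Lemma 4.1 with $W=\emptyset$, the leads of members of $I(B)$ are exactly the subsets of $B$ that are not irreducible. By Gaussian elimination, the $x_U$ with irreducible $U\subseteq B$ span a complement of $I(B)$ in $\mathrm{Fun}(B)$.

Let $\pi_B$ be the projection onto this complement along $I(B)$. It fixes $x_U$ if $U$ is irreducible, and otherwise sends it to a combination of $x_V$ with $V\prec U$.

If $A\subseteq B$ are closed, then both $I(A)$ and its complement are contained in their counterparts for $B$. So $\pi_B$ agrees with $\pi_A$ on $\mathrm{Fun}(A)$. Hence the linear map $\pi$ on $P_{R-1}$ defined by $\pi(x_U)=\pi_{\mathrm{cl}(U)}(x_U)$ agrees with $\pi_B$ on $\mathrm{Fun}(B)$ for every closed $B$. In particular, $\pi(Z)=0$.

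For (a), take $\pi(f)$. For (b), $\pi(f)$ has the same lead as $f$, so it is nonzero. For (c), any $f\in Z\cap\mathrm{Fun}(B)$ has $\pi_B(f)=0$. ∎

**Lemma 4.3 (soundness).** *Let $z\in Z_t$, let $B$ be closed with $t+r(B)<R$, and let $\alpha\in\mathrm{Sol}(B)$. If $z|_\alpha$ is a constant $c$, then $c=0$.*

*Proof.* By (1), $c\chi_\alpha=\chi_\alpha z$ lies in $Z\cap\mathrm{Fun}(B)=I(B)$. Evaluate it at $\alpha$. ∎

**Lemma 4.4 (independent restrictions).** *Let $q\in P_t\setminus Z_t$. There is a closed set $A$ with $r(A)\le t$ and the following property. If $W$ is independent over $A$ and $t+|W|<R$, then $\chi_\omega q\notin Z$ for every assignment $\omega$ to $W$.*

*Proof.* Let $q'\ne0$ be the combination given by Lemma 4.2(a). Put $U=\mathrm{lead}(q')$ and $A=\mathrm{cl}(U)$.

We have $\chi_\omega q'=\chi_\omega\cdot q'|_\omega$. These two factors depend on disjoint sets of variables and have leads $W$ and $U$. So $\chi_\omega q'\in P_{t+|W|}$ has lead $U\cup W$, which is irreducible by Lemma 4.1.

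Thus $\chi_\omega q'\notin Z$ by Lemma 4.2(b), while $\chi_\omega(q-q')\in Z$ by (1). ∎

## 5 A locality lemma over matroids

Fix a closed set $B_0$ and $\alpha_0\in\mathrm{Sol}(B_0)$.

**Definition 5.1.** A **frame** over $(B_0,\alpha_0)$ is a pair $(A,\Psi)$ such that:

- $A\supseteq B_0$ is closed;
- $\Psi$ is a set of quadratic monomials whose variable sets are disjoint two-element subsets of $A$;
- $\mathrm{var}(\Psi)$ is independent over $B_0$.

Its **rank** is $r(A)$. Its **solutions** are the $\alpha\in\mathrm{Sol}(A)$ that extend $\alpha_0$ and kill every member of $\Psi$. It **decides** a monomial $m$ if $\mathrm{var}(m)\subseteq A$ or some member of $\Psi$ divides $m$.

Every frame has a solution, by Lemma 3.2. A decided monomial restricts to a constant under each solution.

**Lemma 5.2 (extension).** *Let $(A,\Psi)$ be a frame with $r(A)+2<R$, and let $m$ be a monomial. Then $m$ is decided by a frame $(A',\Psi')$ with $A'\supseteq A$, $\Psi'\supseteq\Psi$ and $r(A')\le r(A)+2$.*

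*Proof.* If $r(A\cup\mathrm{var}(m))\le r(A)+1$, take $A'=\mathrm{cl}(A\cup\mathrm{var}(m))$ and $\Psi'=\Psi$. Otherwise $m$ has a quadratic divisor $\psi$ on two variables independent over $A$. Take $A'=\mathrm{cl}(A\cup\mathrm{var}(\psi))$ and $\Psi'=\Psi\cup\{\psi\}$. ∎

Every solution of the new frame extends a solution of the old one, and decided monomials stay decided.

**Lemma 5.3 (locality).** *Suppose $(A,\Psi)$ decides every monomial of a set $M$. Then so does some frame of rank at most $r(B_0)+4|M|$, each of whose solutions gives the monomials of $M$ the same values as some solution of $(A,\Psi)$.*

*Proof.* For $\Gamma\subseteq M$ and $J\subseteq\Psi$, let
$$U(\Gamma,J)=B_0\cup(A\cap\mathrm{var}(\Gamma))\cup\mathrm{var}(J).$$
Choose $(\Gamma,J)$ minimizing $r(U(\Gamma,J))-2|\Gamma|-|J|$, and put $C=\mathrm{cl}(U(\Gamma,J))\subseteq A$. The independence of $\mathrm{var}(J)$ and comparison with $(\emptyset,\emptyset)$ give
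$$2|J|\le r(C)-r(B_0)\le2|\Gamma|+|J|.$$
Hence $r(C)\le r(B_0)+4|\Gamma|$. By minimality, all $\Gamma'\subseteq M\setminus\Gamma$ and $J'\subseteq\Psi\setminus J$ satisfy
$$r(C\cup U(\Gamma',J'))\ge r(C)+2|\Gamma'|+|J'|.\tag{2}$$

Apply Theorem 2.2 to two copies of $A\cap\mathrm{var}(m)$ for each $m\in M\setminus\Gamma$ and one copy of $\mathrm{var}(\psi)$ for each $\psi\in\Psi\setminus J$. We obtain distinct representatives forming a set $W\subseteq A$ that is independent over $C$. For $m\in M\setminus\Gamma$, let $\psi_m$ be a quadratic divisor of $m$ on its two representatives. Define
$$\Psi'=J\cup\{\psi_m:m\in M\setminus\Gamma\},\qquad A'=\mathrm{cl}(C\cup\mathrm{var}(\Psi')).$$
This is a frame, of rank at most $r(B_0)+4|\Gamma|+2|M\setminus\Gamma|$.

It clearly decides each $m\in M\setminus\Gamma$. Now let $m\in\Gamma$. If $\mathrm{var}(m)\subseteq A$, then $\mathrm{var}(m)\subseteq C$. Otherwise some $\psi\in\Psi$ divides $m$. Then $\mathrm{var}(\psi)\subseteq C$, so $\psi\in J$ by (2). In both cases $m$ is decided, and its value under a solution is determined by the values on $C$.

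Finally, let $\alpha'$ be a solution of $(A',\Psi')$. Assign $W$ so as to kill all members of $M\setminus\Gamma$ and $\Psi\setminus J$. By Lemma 3.2, this assignment and the restriction of $\alpha'$ to $C$ extend to some $\alpha\in\mathrm{Sol}(A)$. This $\alpha$ is a solution of $(A,\Psi)$. It gives the monomials of $\Gamma$ the same values as $\alpha'$, and both assignments kill those of $M\setminus\Gamma$. ∎

## 6 Space lower bounds for sparse formulas

*Proof of Theorem 1.3.* Define the rank of a monomial by $r(m)=r(\mathrm{var}(m))$, and call $m$ **heavy** if $r(m)>s$. A heavy monomial involves more than $s$ variables. Suppose for a contradiction that every configuration of some refutation $\mathfrak M_0,\dots,\mathfrak M_\ell$ has at most $s$ heavy monomials.

**Splitting a polynomial.** Let $p$ occur in the refutation. For integers $\theta\ge s$, let $\nu(\theta)$ be the number of monomials of $p$ with rank in $(s,\theta]$. Let $\theta=\theta(p)$ be the least maximizer of $\nu(\theta)-\theta$. Write
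$$p=\mathrm{low}(p)+\mathrm{high}(p),$$
where $\mathrm{high}(p)$ consists of the terms of rank greater than $\theta$. List their monomials as $m_1,\dots,m_u$ in nondecreasing order of rank.

Maximality gives $\theta-s\le\nu(\theta)$, and $\nu(\theta+j)-\nu(\theta)\le j$ for all $j\ge0$. Also $\nu(\theta)+u\le s$. Therefore
$$\theta+u\le2s,\qquad r(m_i)\ge\theta+i\quad(1\le i\le u).\tag{3}$$

Call $p$ **clean** if $\mathrm{low}(p)\in Z_{2s}$. Since $k\le s$, every axiom has zero high part and is clean. The polynomial $1$ is not clean, by Lemma 4.3.

Suppose $p$ is inferred from clean premises. Define its **shadow** $g$ by applying the same inference to the high parts of the premises. Thus $g=a\,\mathrm{high}(p_1)+b\,\mathrm{high}(p_2)$ or $g=v\,\mathrm{high}(p_1)$. The premises lie in one configuration, so $g$ has at most $s$ monomials. By (1),
$$p-g\in Z_{2s+1}.\tag{4}$$

Let $p^*$ be the first polynomial in the refutation that is not clean. It is inferred from some configuration $\mathfrak M_\tau$. Let $g^*$ be its shadow.

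**Claim 1.** *There are a closed set $B_0$ of rank at most $3s$ and $\alpha_0\in\mathrm{Sol}(B_0)$ such that $g^*|_{\alpha_0}$ is a nonzero constant.*

Let $\theta$ and $m_1,\dots,m_u$ be as above for $p^*$. Then $q=\mathrm{low}(p^*)$ lies in $P_\theta\setminus Z_\theta$. Take the set $A$ given by Lemma 4.4. Starting from $W=\emptyset$, we build a set $W$ independent over $A$ and an assignment $\omega$ to it.

First process $m_1,\dots,m_u$ in order. When we reach $m_i$, we have $r(A\cup W)\le\theta+i-1<r(m_i)$ by (3). So $m_i$ has a variable outside $\mathrm{cl}(A\cup W)$. Add it to $W$, with a value that kills $m_i$.

Then process the monomials of $g^*$. If the current monomial has a variable outside $\mathrm{cl}(A\cup W)$, kill it in the same way. Otherwise leave it alone.

At the end, put $B_0=\mathrm{cl}(A\cup W)$. We have $|W|\le2s$ and $r(B_0)\le\theta+|W|\le3s$. Every monomial of $g^*$ is killed by $\omega$ or has all its variables in $B_0$. Hence $\chi_\omega g^*\in\mathrm{Fun}(B_0)$.

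Since $\omega$ kills all monomials of $\mathrm{high}(p^*)$, (1) and (4) give
$$\chi_\omega q-\chi_\omega g^*=\chi_\omega(p^*-g^*)\in Z_{4s+1}\subseteq Z.$$
By Lemma 4.4, $\chi_\omega q\notin Z$. So $\chi_\omega g^*\notin I(B_0)$, and this function is nonzero at some $\alpha_0\in\mathrm{Sol}(B_0)$. Such an $\alpha_0$ extends $\omega$, which proves the claim.

Let $M_i$ be the set of monomials occurring in the high parts of members of $\mathfrak M_i$. They are all heavy, so $|M_i|\le s$.

**Claim 2.** *For each $i\le\tau$ there is a frame over $(B_0,\alpha_0)$ of rank at most $7s$ that decides $M_i$, and whose solutions $\alpha$ all satisfy $\mathrm{high}(p)|_\alpha=0$ for every $p\in\mathfrak M_i$.*

Start with $(B_0,\emptyset)$. Erasures and axiom downloads require no change.

Suppose step $i\le\tau$ infers $p$, with shadow $g$. By Lemma 5.2, extend the current frame to one of rank at most $9s$ that also decides the monomials of $\mathrm{high}(p)$. Let $\alpha$ be a solution of this frame. Then $\mathrm{high}(p)|_\alpha$ is a constant, and $g|_\alpha=0$ by induction.

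Since $p$ is clean, (4) gives $\mathrm{high}(p)-g\in Z_{2s+1}$. As $(2s+1)+9s<R$, Lemma 4.3 shows that the constant is zero. Now Lemma 5.3, applied to $M_i$, reduces the rank to at most $3s+4s$ and preserves the required property. This proves the claim.

Take a solution $\alpha$ of the frame for $i=\tau$. Claim 2 gives $g^*|_\alpha=0$. But $\alpha$ extends $\alpha_0$, contradicting Claim 1. This proves the first statement.

**Semantical refutations.** Suppose a semantical refutation has monomial space at most $s$. Work over $B_0=\emptyset$. We maintain a frame $(A,\Psi)$ of rank at most $4s$ that decides all monomials in memory, and whose solutions make all polynomials in memory zero.

When a clause $C$ is downloaded, replace $A$ by $\mathrm{cl}(A\cup\mathrm{var}(C))$. At any other step, use Lemma 5.2 to decide the new monomials. In this case the new polynomials vanish at every Boolean zero of the old configuration, and hence under every solution.

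In both cases the rank stays at most $6s$, and Lemma 5.3 brings it back to at most $4s$. Since frames have solutions, no configuration contains $1$, a contradiction. ∎

## 7 Space bounds for random $k$-CNFs

Let $k,\Delta,\varphi$ be as in Theorem 1.1, and put
$$T=n\Delta^{-1/(k-2)}=S\log\Delta.$$
Then $T\ge\log n$ and $S\ge1/(k-2)$.

**Lemma 7.1.** *With high probability, $\varphi$ is $\big(T/1000,\ 1/(4\log\Delta)\big)$-sparse.*

For the upper bound, we build partial assignments by two kinds of steps. A **decision** branches on both values of an unassigned variable. A **propagation** takes a clause with $k-1$ false literals and one unassigned literal, and makes that literal true.

**Lemma 7.2.** *There is a constant $\Delta_0=\Delta_0(k)$ such that, for $\Delta\ge\Delta_0$ and $t=\lceil48kT\rceil$, the following hold with high probability.*

- (a) *For every assignment $\rho$ to $t$ variables, the clauses of width two in $\varphi|_\rho$ are jointly unsatisfiable.*
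- (b) *There is a tree of decisions and propagations in which every branch assigns $t$ variables and makes $O(S)$ decisions.*

*Proof of Theorem 1.1.* For parts 1 and 2, apply Lemma 7.1 and Theorem 1.3 with $s=\lfloor S/96000\rfloor$. Fact 2.1 transfers the bound to Resolution. If $S$ is below a constant depending on $k$, these parts hold trivially, since every refutation downloads a clause.

By Fact 2.1, it suffices to prove part 3 for Resolution. If $\Delta<\Delta_0$, then $S=\Theta(n)$ and the general upper bounds apply. Otherwise take the tree of Lemma 7.2(b), and let $d=O(S)$ bound the number of decisions on a branch.

Consider a leaf, with assignment $\rho$. An unsatisfiable 2-CNF has a variable $y$ with implication paths from $y$ to $\neg y$ and from $\neg y$ to $y$ [APT79]. Take shortest such paths in the 2-CNF of Lemma 7.2(a). Resolve the corresponding clauses of $\varphi$ along each path, and then resolve on $y$. This yields a clause falsified by $\rho$.

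Next remove the propagated variables from this clause in reverse order, resolving with the clauses that propagated them. The result contains only negations of decisions, so it has width at most $d$. All the work at the leaf stores $O(1)$ clauses, each of width at most $t+2$.

Combine the leaf clauses by a depth-first traversal. At a decision, resolve the clauses of the two children, or pass one of them up if it omits the decision variable. This stores at most one clause of width at most $d$ for each decision on the current branch. The clause space is $d+O(1)$, and the total space is $O(d^2+t)=O(S^2+S\log\Delta)$. ∎

## References

- [ABRW02] M. Alekhnovich, E. Ben-Sasson, A. Razborov, A. Wigderson. Space complexity in propositional calculus. *SIAM J. Comput.* 31(4), 2002.
- [AD08] A. Atserias, V. Dalmau. A combinatorial characterization of resolution width. *J. Comput. Syst. Sci.* 74(3), 2008.
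- [APT79] B. Aspvall, M. Plass, R. Tarjan. A linear-time algorithm for testing the truth of certain quantified Boolean formulas. *Inf. Process. Lett.* 8(3), 1979.
- [AR03] M. Alekhnovich, A. Razborov. Lower bounds for polynomial calculus: non-binomial case. *Proc. Steklov Inst. Math.* 242, 2003.
- [BBG+15] P. Bennett, I. Bonacina, N. Galesi, T. Huynh, M. Molloy, P. Wollan. Space proof complexity for random 3-CNFs. arXiv:1503.01613.
- [BG15] I. Bonacina, N. Galesi. A framework for space complexity in algebraic proof systems. *J. ACM* 62(3), 2015.
- [BGT14] I. Bonacina, N. Galesi, N. Thapen. Total space in resolution. *FOCS*, 2014.
- [BKPS02] P. Beame, R. Karp, T. Pitassi, M. Saks. The efficiency of resolution and Davis–Putnam procedures. *SIAM J. Comput.* 31(4), 2002.
- [Bon16] I. Bonacina. Total space in resolution is at least width squared. *ICALP*, 2016.
- [BSG03] E. Ben-Sasson, N. Galesi. Space complexity of random formulae in resolution. *Random Struct. Algorithms* 23(1), 2003.
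- [FKR16] U. Feige, M. Krivelevich, D. Reichman. Contagious sets in random graphs. arXiv:1602.01751.
- [GKT25] N. Galesi, L. Kołodziejczyk, N. Thapen. Polynomial calculus space and resolution width. *Theory of Computing* 21(6), 2025. Preliminary version in *FOCS*, 2019.
- [Hru93] E. Hrushovski. A new strongly minimal set. *Ann. Pure Appl. Logic* 62, 1993.
- [MN15] M. Mikša, J. Nordström. A generalized method for proving polynomial calculus degree lower bounds. *CCC*, 2015.
- [Rad42] R. Rado. A theorem on independence relations. *Quart. J. Math.* 13, 1942.
- [Rob16] A. Roberts. Tree matchings. arXiv:1612.01694.

## A Proof of Lemma 7.1

Put $\eta=1/(4\log\Delta)\le1/4$. Let $1\le b\le T/1000$ and $j=\lfloor(1-\eta)b\rfloor+1\ge3b/4$. A fixed set of $b$ variables contains at least $j$ clauses with probability at most $(e\Delta n(b/n)^k/j)^j$. Since $\Delta=(n/T)^{k-2}$,
$$\frac{e\Delta n(b/n)^k}{j}\le\frac{4b}{n}\Big(\frac bT\Big)^{k-2}\le\frac{4b^2}{nT}\le1.$$
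So the probability that some set of size $b$ violates sparsity is at most
$$\Big[\frac{en}{b}\Big(\frac{4b^2}{nT}\Big)^{1-\eta}\Big]^b\le\Big[4e\Big(\frac nT\Big)^{\eta}\Big(\frac bT\Big)^{1-2\eta}\Big]^b\le\big(13\sqrt{b/T}\big)^b.$$
Here we used $(n/T)^\eta\le\Delta^\eta=2^{1/4}$. As $13\sqrt{b/T}\le1/2$, the sum over $b$ is at most $\sum_b13\sqrt{b/T}\,2^{1-b}=O(T^{-1/2})=o(1)$. ∎

## B Proof of Lemma 7.2

Put $\Lambda=\ln(n/t)$. By choosing $\Delta_0$ large, we may assume that $\Lambda$ exceeds any given constant. In particular $t\le n/4$, $\Lambda\ge2$ and $\Lambda=\Theta(\log\Delta)$.

Both properties are preserved when clauses are added. So we may draw a Poisson number of clauses with mean $\Delta n/2$, since this number is at most $\Delta n$ with high probability. Distinct clauses are then present independently. Any $h$ given clauses are all absent with probability $e^{-\lambda h}$, where
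$$\lambda=\frac{\Delta n}{2^{k+1}\binom nk}\ge\frac1{3nT^{k-2}}.$$

**(a)** Fix a total assignment $\sigma$ and a set $U$ of $t$ variables. The number of clauses falsified by $\sigma$ that have exactly $k-2$ variables in $U$ is
$$\binom t{k-2}\binom{n-t}2\ge48T^{k-2}\cdot\frac{n^2}8.$$
They are all absent with probability at most $e^{-2n}$. A union bound over at most $4^n$ pairs $(\sigma,U)$ proves (a).

**(b)** For $1\le i\le t$, let $w(i)=1+k\ln(t/i)$. Then $\sum_iw(i)\le(k+1)t$. For $u<t$, let $u^+$ be the largest $v\le t$ with $\sum_{u<i<v}w(i)\le\Lambda/8$. Note that $u^+>u$. We show that the following holds with high probability.

> For every assignment $\rho$ to $u$ variables, where $k-2\le u<t$, there is an unassigned variable $x$ such that both $\rho\cup\{x=1\}$ and $\rho\cup\{x=0\}$ extend by propagations to $u^+$ variables.

This implies (b). Make $k-2$ arbitrary decisions, and then apply the statement repeatedly. Whenever $u^+<t$, we have $\sum_{u<i\le u^+}w(i)>\Lambda/8$. So a branch makes at most $k-1+8(k+1)t/\Lambda=O(S)$ decisions.

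To prove the statement, fix $\rho$ and run $\lfloor n/(4\Lambda)\rfloor$ trials. A variable is *fresh* if it is outside the domain of $\rho$ and has not yet been assigned in any trial. A trial picks a fresh $x$ and tries to extend first $\rho\cup\{x=1\}$, and then $\rho\cup\{x=0\}$, to $u^+$ variables.

At each step, let $\ell$ be the literal made true most recently. Inspect all clauses that consist of $\neg\ell$, of $k-2$ other currently false literals, and of one literal on a fresh variable. If one of them is present, propagate with it. Otherwise the trial fails.

Since $w(i)\ge1$, a trial uses at most $1+\Lambda/4\le\Lambda$ variables. So at least $n/2$ variables are always fresh.

No clause is inspected twice. A clause inspected at two steps would have the same unique fresh variable at both. The variable of the later literal $\ell$ would then already be non-fresh at the earlier step. This can happen only if the later step starts the branch $x=0$ and the earlier step belongs to the branch $x=1$ of the same trial. But the clause then contains the literal $x$, which was true at the earlier step, a contradiction.

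When $i$ variables are assigned, with $k-1\le i<t$, a step inspects at least $\binom{i-1}{k-2}n\ge(i/k)^{k-2}n$ clauses. This number times $\lambda$ is at least $y=(i/t)^k$. So, conditionally on the past, the step succeeds with probability at least
$$1-e^{-y}\ge y/e=e^{-w(i)}.$$
Each trial therefore succeeds with conditional probability at least $e^{-\Lambda/4}$. All trials fail with probability at most
$$\exp\Big(-\frac{ne^{-\Lambda/4}}{8\Lambda}\Big)=\exp\Big(-t\,\frac{e^{3\Lambda/4}}{8\Lambda}\Big).$$
There are at most $(2en/t)^t\le e^{t(\Lambda+2)}$ choices of $\rho$. For large enough $\Lambda$, the total failure probability is at most $e^{-t}=o(1)$. ∎

## C Proof of Theorem 1.4

**The formula.** We use a Tseitin formula on a long grid, with some edge variables replaced by wide disjunctions. Let $L_0=1$ and $L_q=(s+1)(L_{q-1}+2s)$. The grid has $L_s$ columns, $s$ *plain* rows, and $s$ *special* rows numbered $1,\dots,s$.

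Horizontal edges in special rows are *special*, and each carries $s^2+1$ variables. All other edges are *plain*, and each carries one variable. The *value* of an edge is the disjunction of its variables.

Give one vertex charge 1 and all others charge 0. The constraint at a vertex says that the values of its edges sum to its charge modulo 2. Every assignment violates an odd number of constraints.

We encode each constraint by *long clauses*. Take a violating pattern of edge values, and choose one variable from each edge of value 1. The corresponding long clause contains the negations of the chosen variables and all variables of the edges of value 0. Include this clause for every pattern and every choice.

Finally, replace each long clause $\ell_1\vee\dots\vee\ell_h$ by
$$z_0,\qquad \neg z_{i-1}\vee\ell_i\vee z_i\quad(1\le i\le h),\qquad\neg z_h,$$
using new variables $z_i$ for each long clause.

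**The space upper bound.** Each long clause can be derived in constant clause space, and hence in constant monomial space.

For an edge $e$ with variables $x_1,\dots,x_h$, put $\mu_j=\bar x_1\cdots\bar x_j$ and $m_e=\mu_h$. Suppose $p$ has $O(1)$ monomials and each $px_j$ is derivable in constant space. Then so is $p(1-m_e)$, by iterating
$$p(1-\mu_j)=p(1-\mu_{j-1})+\mu_{j-1}\,px_j-p\,\mu_{j-1}(x_j+\bar x_j-1).$$

Fix a vertex $v$ and a violating pattern. Applying this observation at most four times, we derive in constant space the product of the factors $1-m_e$ for edges of value 1 and $m_e$ for edges of value 0. In characteristic 2, the sum of these products over the violating patterns is
$$\mathrm{charge}(v)+\sum_{e\ni v}(1-m_e).$$
Indeed, both expressions are multilinear in the $m_e$ and agree on Boolean values.

Add these vertex polynomials column by column, from top to bottom. The running sum contains only a constant and the $m_e$ for edges with exactly one processed endpoint. There are at most $2s+1$ such edges. The final sum is $1$.

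**The width lower bound.** We use the pebble game of [AD08]. A prover with $s^2$ pebbles may remove a pebble or place one on a variable. An adversary gives each newly pebbled variable a value.

Given a refutation of width less than $s^2$, the prover can walk back from the empty clause, always keeping a falsified clause pebbled, until an initial clause is falsified. It therefore suffices to give an adversary who never falsifies an initial clause.

The adversary keeps an assignment $\sigma$ to all edge variables. Each pebble *pins* one edge variable and is *located* in a column.

- A pebble on an edge variable pins that variable and is answered by $\sigma$. It is located in the leftmost column that the edge meets.
- A pebble on a variable $z_i$ of a long clause at $v$ is located in the column of $v$. It pins the variable of a literal $\ell_j$ that is true under $\sigma$. All pebbles currently on that long clause use the same $j$. The answer is $z_i=1$ exactly when $i<j$.

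If pinned variables are never changed, no initial clause is falsified. Note that the edge of a pinned variable meets the column in which its pebble is located.

A *$q$-block* is an interval of $L_q$ columns. For a block $I$, let $I^+$ be $I$ extended by $s$ columns on each side. For $q\ge1$, a $q$-block splits into $s+1$ *slots*, each of the form $J^+$ for a $(q-1)$-block $J$.

The adversary keeps $q$-blocks $I_q$ for $0\le q\le s$, where $I_s$ is the whole grid and $I_{q-1}^+$ is a slot of $I_q$. She maintains three invariants.

1. The assignment $\sigma$ violates exactly one constraint, at a vertex in the column $I_0$.
2. At most $qs$ pebbles are located in $I_q$, for each $q$.
3. For $q\ge1$, the edges of special row $q$ with both ends in $I_{q-1}^+$ have value 0.

The plain edges within any interval of columns connect all its vertices. By flipping plain edges along paths, we can therefore replace any odd set of violated vertices in the interval by any single vertex in it. In particular, the invariants can be established initially, with all special edges of value 0.

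Removing a pebble preserves the invariants. Suppose a pebble is placed. If invariant 2 still holds, the pebble is not located in $I_0$. All long clauses in its column are then true, and the adversary can answer.

Otherwise she changes $\sigma$ before answering. Let $q-1$ be the largest index at which invariant 2 fails. Then $q\le s$, as there are only $s^2$ pebbles. At most $s-1$ pebbles are located in $I_q\setminus I_{q-1}$. Hence she can find:

- another slot $J^+$ of $I_q$ that contains no pebble;
- a column $c$ in $I_{q-1}^+\setminus I_{q-1}$, on the side facing $J^+$, that contains no pebble;
- a plain row in which no edge with both ends in $I_q\setminus I_{q-1}$ has a pinned variable.

Consider the following path from the violated vertex. It goes vertically to special row $q$, along that row to column $c$, vertically to the chosen plain row, and along that row into $J^+$.

No plain edge on this path has a pinned variable, since $I_0$ contained no earlier pebble. Each special edge on it has value 0 by invariant 3, and has an unpinned variable. So she can flip the values of all edges on the path. This moves the violated vertex into $J^+$.

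No edge with both ends in $J^+$ has a pinned variable. She sets all variables of the special edges there to 0, and chooses new blocks $I_0\subset\dots\subset I_{q-1}=J$. She then flips plain edges within $J^+$ so that the only violated vertex lies in the new $I_0$.

Invariant 1 now holds. Invariant 2 holds below $q$ because $J$ contains no pebble, and at the other indices by the choice of $q$. Invariant 3 holds at indices up to $q$ because $J^+$ was cleared. It holds at larger indices because the only special edges given value 1 were in row $q$.

The adversary can now answer, so she never loses. ∎
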